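\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Ob{{\mathcal O}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{A logarithmic gap for the resolvent outside planar obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cutoff Dirichlet resolvent outside any smooth trapping obstacle
in the plane is bounded below by $k^{-1}\ln k$ at every large frequency $k$. The
order is optimal. Nothing is assumed about the trapped rays, which may graze, glide
or branch. The proof finds a bouncing ball orbit on the frontier of a totally convex
set, and propagates a beam along its free side for a logarithmic time.
\end{abstract}

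\maketitle

\section{Introduction}

Let $\Ob\subset\R^2$ be the closure of a bounded open set with $C^\infty$ boundary,
such that $\Omega=\R^2\setminus\Ob$ is connected. We write $\nu$ for the unit normal
to $\partial\Omega$ pointing into $\Omega$, and
\[
R(\lambda)=(-\Delta-\lambda^2)^{-1},\qquad \im\lambda>0,
\]
for the resolvent of the Dirichlet Laplacian in $\Omega$. Fix
$\chi\in C_0^\infty(\R^2)$ equal to $1$ near the convex hull of $\Ob$. The operator
$\chi R(\lambda)\chi$ on $L^2(\Omega)$ continues meromorphically to
$\{\re\lambda>0\}$, with no real pole \cite[Chapter 4]{DZ}. Its poles are the
resonances.

A \emph{ray} is the projection to $\overline\Omega$ of a generalized
bicharacteristic of Melrose and Sj\"ostrand \cite{MS}, \cite[Section 24.3]{Ho},
parametrized by arc length. The obstacle is \emph{trapping} if some ray defined on
$\R$ is bounded. Since limits of rays are rays, this is the negation of the usual
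nontrapping condition, which asks that all rays leave a large disc in uniform time.
In the nontrapping case one has the following classical estimate.

\begin{theorem}\label{t1}
If $\Ob$ is not trapping, then for $k\geq1$,
\begin{equation}\label{e1}
\Vert\chi R(k)\chi\Vert\lesssim k^{-1}.
\end{equation}
\end{theorem}

This follows from the propagation of singularities of \cite{MS} and the method of
Vainberg \cite{Va}. It was first obtained under a slightly stronger assumption by
Morawetz, Ralston and Strauss \cite{MRS}. We refer to \cite{CSGS} for the history.

Less is known in the converse direction. Ralston \cite{Ra} showed that uniform local
energy decay fails if a bounded set contains arbitrarily long transversally
reflected rays. His argument gives no rate. It also does not cover all smooth
obstacles, since rays can branch at points of infinite order contact \cite{Ta}. For
smooth potentials, Bony, Burq and Ramond \cite{BBR} proved that trapping costs at
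least a logarithm, for the supremum of the resolvent norm over an energy interval.
They follow a coherent state along a trapped trajectory for a logarithmic time. For
an obstacle this propagation is not available when the trapped ray is tangent to the
boundary, and to our knowledge it was not known whether trapping always costs a
logarithm. We settle this question in the plane.

We need one definition. In suitable orthonormal coordinates $(x,y)$, consider a
segment $[0,d]\times\{0\}$. Assume that there are $y_0>0$ and smooth functions $a,b$,
with $a(0)=a'(0)=b(0)=b'(0)=0$, such that
\begin{equation}\label{e2}
D=\{(x,y);\ 0<y<y_0,\ -a(y)<x<d+b(y)\}\subset\Omega
\end{equation}
and the two lateral sides of $D$ lie in $\partial\Omega$. Thus the segment is normal
to the boundary at both ends and its upper side is free. The obstacle may touch it
from below in an arbitrary way. Put $\alpha_0=1+da''(0)$ and $\alpha_1=1+db''(0)$. We
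call the segment an \emph{admissible chord} if moreover
\begin{equation}\label{e3}
\alpha_0>0,\qquad\alpha_1>0,\qquad\alpha_0\alpha_1\geq1 .
\end{equation}
Its Lyapunov exponent $\mu\geq0$ is given by $\cosh(\mu d)=\sqrt{\alpha_0\alpha_1}$.
Our main result is the following.

\begin{theorem}\label{t2}
The following conditions are equivalent:
\begin{enumerate}[i)]
\item The obstacle $\Ob$ is trapping.
\item There is an admissible chord.
\item For all $k$ large enough,
\begin{equation}\label{e4}
\Vert\chi R(k)\chi\Vert\gtrsim k^{-1}\ln k .
\end{equation}
\end{enumerate}
\end{theorem}

So every smooth planar obstacle satisfies either \eqref{e1} or \eqref{e4}. The lower
bound holds at each large frequency, without taking a supremum. In particular, a
bound $o(k^{-1}\ln k)$ along a single sequence $k\to\infty$ already implies that
$\Ob$ is nontrapping.

The order in \eqref{e4} is optimal, since Burq \cite[Proposition 4.4]{Bu}, building
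on Ikawa \cite{Ik}, proved the reverse inequality outside two strictly convex bodies.
The proof also gives a constant. For any admissible chord,
\begin{equation}\label{e5}
\liminf_{k\to+\infty}\frac{k}{\ln k}\Vert\chi R(k)\chi\Vert\geq\frac1{12\pi\mu},
\end{equation}
where the right side is $+\infty$ if $\mu=0$. In that case we have in addition
\begin{equation}\label{e6}
\Vert\chi R(k)\chi\Vert\gtrsim k^{-4/5}\qquad\text{for large }k\in\tfrac\pi d\N .
\end{equation}
This is the exponent found by Christianson and Metcalfe \cite{CM} at a cubic
inflection of a warped product. We do not claim that the constant in \eqref{e5} is
optimal.

Below the real axis the loss is a power of $k$. Dyatlov and Waters \cite{DW} proved a
bound of this type for metrics and potentials, in the absence of a boundary.

\begin{theorem}\label{t3}
Assume that $\Ob$ is trapping, and let $\mu$ be the exponent of an admissible chord.
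Let $H>0$ and $c>0$ with $6\mu c<1$. For $k$ large enough, either the rectangle
$Q_k=[k-\ln k,k+\ln k]+i[-H,1]$ contains a resonance, or
\begin{equation}\label{e7}
\sup_{\lambda\in Q_k}\Vert\chi R(\lambda)\chi\Vert\gtrsim k^{cH-1}.
\end{equation}
\end{theorem}

Ikawa's modified Lax--Phillips conjecture predicts infinitely many resonances in some
strip for every trapping obstacle (see \cite{CP}). Theorem \ref{t3} does not prove it.
It shows that, in the plane, no fixed power of the frequency can bound the resolvent
at high frequency in all strips.

We make no attempt to follow the given trapped ray. We take the smallest totally
convex set which contains it, and show that the frontier of this set contains an
admissible chord. Totally convex sets are borrowed from Cheeger and Gromoll \cite{CG}.
The use of convexity for planar obstacles goes back to \cite[Section 4]{MRS}. Next to
the chord we build a reflected geometric optics beam, as in \cite{Ra,Ik}, which never
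meets a glancing point. As in \cite{BBR}, the logarithm is the time during which the
beam can be followed. As in \cite{DW}, the beam drifts away from the orbit, so that
its successive passages do not cancel. The geometric step is two-dimensional, and we
claim nothing in higher dimensions.

\section{Proof of Theorem \ref{t2}}

By Theorem \ref{t1}, iii) implies i). Steps 1 to 3 prove that i) implies ii), and
Steps 4 and 5 prove that ii) implies iii).

\subsection*{Step 1: a minimal totally convex set}

Call \emph{path} a continuous curve $\gamma$ in $\overline\Omega$ such that, at each
interior time $t$, one of the following holds:
\begin{enumerate}[(a)]
\item $\gamma(t)\in\partial\Omega$, the curve is affine with unit speed on each side
of $t$, and its velocity jumps by a positive multiple of $\nu$;
\item $\gamma(t+r)=\gamma(t)+rv+\frac12r^2\kappa\nu+o(r^2)$ as $r\to0$, with $|v|=1$
and $\kappa\geq0$, the term $\kappa\nu$ being absent if $\gamma(t)\in\Omega$.
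\end{enumerate}
Rays are paths, by \cite[Definition 24.3.7]{Ho}. Case (a) is a transversal
reflection. At any other time the velocity is differentiable, and its derivative is
zero or, for the gliding vector field, a nonnegative multiple of $\nu$. We use nothing
else about rays. Every straight segment contained in $\overline\Omega$ is also a path.

\begin{lemma}\label{l1}
Let $f$ be smooth on an open set $U\subset\R^2$, with $\Hess f\geq2c_0>0$ on $U$ and
$\partial_\nu f\geq0$ on $U\cap\partial\Omega$. If a path $\gamma$ stays in $U$ on an
open interval, then $g(t)=f(\gamma(t))-c_0t^2/2$ is convex there.
\end{lemma}

\begin{proof}
In both cases (a) and (b), Taylor's formula gives
\[
g(t+r)+g(t-r)-2g(t)\geq c_0r^2+o(r^2)\qquad\text{as }r\to0^+ .
\]
Hence the difference of $g$ and an affine function has no local maximum. Since $g$ is
continuous, it is convex.
\end{proof}

A compact set $K\subset\overline\Omega$ is \emph{totally convex} if it contains every
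path whose two endpoints are in $K$. The intersection of $\overline\Omega$ with a
large closed disc centered at $0$ is totally convex, by Lemma \ref{l1} applied to
$|z|^2$ outside the disc. Assume i), and let $\gamma_0$ be a bounded ray defined on
$\R$. From now on, $K$ is the intersection of all totally convex sets containing the
range of $\gamma_0$. It is the smallest such set.

\begin{lemma}\label{l2}
Let $z_0\in K$, and let $f$ be smooth near $z_0$ with $\Hess f(z_0)>0$. If
$z_0\in\partial\Omega$, assume also that $\partial_\nu f(z_0)>0$. Then $f|_K$ does not
have a local maximum at $z_0$.
\end{lemma}

\begin{proof}
Suppose it does. After subtracting a small multiple of $|z-z_0|^2$, the maximum is
strict. There are then an open disc $B$ centered at $z_0$ and a number
$\ell<f(z_0)$, such that Lemma \ref{l1} applies near $\overline B$ and $f<\ell$ on
$K\cap\partial B$. The set $Z=\{z\in K\cap B;\ f(z)>\ell\}$ is open in $K$, and
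$f=\ell$ on $\overline Z\setminus Z$.

Let $\gamma$ be either $\gamma_0$ or a path with endpoints in $K\setminus Z$. It stays
in $K$. Suppose that $\gamma^{-1}(Z)$ has a component $I$, which is an open interval.
On $I$ the function $f\circ\gamma$ is bounded and uniformly convex, so $I$ is bounded.
Since $f\circ\gamma=\ell$ at both ends of $I$, convexity gives $f\circ\gamma\leq\ell$
on $I$, which is absurd. Thus $K\setminus Z$ is totally convex and contains
$\gamma_0$. This contradicts the minimality of $K$.
\end{proof}

The set $K$ meets $\Omega$. Otherwise $\gamma_0$ would be a differentiable unit speed
curve in $\partial\Omega$, and would run through a whole component $\Gamma$ of
$\partial\Omega$. As $\Omega$ is connected and unbounded, it lies outside the Jordan
curve $\Gamma$. Then $f=|z|^2$ would contradict Lemma \ref{l2} at a point of $\Gamma$
farthest from $0$.

Since $\Omega$ is connected and $K$ is compact, some point $z_0\in K\cap\Omega$ is not
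interior to $K$. The intersection of $K$ with a small disc around $z_0$ is convex, so
it has a supporting line at $z_0$. Choose coordinates such that $z_0$ lies on
$\{y=0\}$ and $K\subset\{y\leq0\}$ near $z_0$.

\subsection*{Step 2: the supporting line gives a chord}

We say that a point of $K\cap\{y=0\}$ is \emph{exposed} if it has a neighborhood $B$
with $B\cap\{y>0\}\subset\Omega\setminus K$. The point $z_0$ is exposed. At an exposed
point of $\partial\Omega$ we have $\nu=(0,1)$. Total convexity gives
\begin{equation}\label{vis}
P\text{ exposed},\quad z\in K\cap\{y>0\}
\quad\Longrightarrow\quad[P,z]\not\subset\overline\Omega .
\end{equation}

Let $z_1=(x_1,0)\in K$, and assume that $z_1\in\Omega$, or that
$z_1\in\partial\Omega$ and $\nu_y(z_1)>0$. There is $L\geq1$ such that, for every
small $\eta>0$, the box
\[
N=\{|x-x_1|\leq\eta,\ |y|\leq3L\eta\}
\]
satisfies $\overline\Omega\cap N=\{(x,y)\in N;\ y\geq h(x)\}$, where $h$ is
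$L$-Lipschitz, and $\nu_y>0$ on $\partial\Omega\cap N$. If $z_1\in\Omega$, we take
$h=-4L\eta$.

\begin{lemma}\label{l3}
Assume that $K$ meets neither the top side of $N$ nor the part $y>0$ of its left side.
Then, for each $x_2\in\,]x_1,x_1+\eta]$, the set $K\cap N$ contains a point $(x_2,y)$
with $y\geq0$.
\end{lemma}

\begin{proof}
Suppose that this fails for some $x_2$. Put $N'=N\cap\{x\leq x_2\}$,
$P=(x_1-\eta,0)$ and $f=y+\epsilon|z-P|^2$, with $\epsilon>0$ small. Then $f(z_1)>0$,
and $\partial_\nu f>0$ on $\partial\Omega\cap N$.

On the left side of $N'$, points of $K$ have $y\leq0$, so $f=y+\epsilon y^2\leq0$. On
the right and bottom sides, $y$ is bounded above on $K$ by a negative constant, so
$f<0$. The top side does not meet $K$. Hence the maximum of $f$ on $K\cap N'$ is
attained in the interior of $N'$, contrary to Lemma \ref{l2}.
\end{proof}

If $z_1$ is exposed and $\eta$ is small, then $N\cap\{y>0\}\subset\Omega\setminus K$.
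Lemma \ref{l3} and its mirror image then show that all points $(x,0)$ with
$|x-x_1|<\eta$ are exposed. So the exposed points form a bounded open subset of the
line. After a translation, the component containing $z_0$ is $]0,d[\,\times\{0\}$. Its
endpoint $z_1=(d,0)$ belongs to $K$ and is not exposed. We claim that
$z_1\in\partial\Omega$ and $\nu_y(z_1)=0$.

Suppose first that $z_1\in\Omega$ or $\nu_y(z_1)>0$. Take a box $N$ as above with
$\eta<d$. The point $P=(d-\eta,0)$ is exposed, and $h(d-\eta)\leq0$. A segment from $P$
to the top side of $N$ is vertical or has slope at least $3L/2$, so it lies in
$\overline\Omega$. The same is true of a vertical segment going up from $P$ in $N$. By
\eqref{vis}, Lemma \ref{l3} applies. Therefore
\begin{equation}\label{col}
\text{for each }x\in[d-\eta,d+\eta],\ K\cap N
\text{ contains a point }(x,y)\text{ with }y\geq0 .
\end{equation}
Assume that $K\cap N\cap\{y>0\}$ is not empty. This set stays away from the left side
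of $N$, because $P$ is exposed and the part $y>0$ of that side misses $K$. So the slope
$y/(x-d+\eta)$ attains on it a maximum $\rho>0$, at some point $z^*$. For each
$x\in\,]d-\eta,d+\eta]$, the point given by \eqref{col} satisfies
\[
h(x)\leq y\leq\rho\,(x-d+\eta).
\]
Thus $[P,z^*]\subset\overline\Omega$, contrary to \eqref{vis}. We conclude that
$K\cap N\subset\{y\leq0\}$. Now \eqref{col} gives $h\leq0$ on $[d-\eta,d+\eta]$, so
$z_1$ is exposed. This is a contradiction.

Suppose next that $z_1\in\partial\Omega$ and $\nu_y(z_1)<0$. Let $P=(x,0)$ with $x<d$
close to $d$. This point is exposed. It is not on $\partial\Omega$, since $\nu_y<0$
near $z_1$. If $z$ is a point of $\partial\Omega$ nearest to $P$, then
$P-z=|P-z|\nu(z)$ and $\nu_y(z)<0$, so $z\in\{y>0\}$. The path which goes from $P$ to
$z$ and back has both endpoints in $K$. Hence $z\in K$, contrary to \eqref{vis}.

This proves the claim. Since the segment lies in $\overline\Omega$, we get
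$\nu(d,0)=(-1,0)$, and by symmetry $\nu(0,0)=(1,0)$. Near these two points the
boundary is given by graphs $x=d+b(y)$ and $x=-a(y)$. All the points in between are
exposed, so \eqref{e2} holds for small $y_0$ by compactness.

\subsection*{Step 3: the chord does not focus}

Consider the billiard formed by the two graphs alone, for both signs of $y$. Unfold
the orbit along the chord by its arc length $\sigma$, so that the reflections occur at
$\sigma=jd$, on the left if $j$ is even. A \emph{Jacobi field} is the linearized height
of nearby trajectories. It is a continuous function $w(\sigma)$, affine between
reflections, whose derivative jumps at $jd$ by $2a''(0)w$ for even $j$ and by
$2b''(0)w$ for odd $j$. With $w_j=w(jd)$, and the index of $\alpha_j$ read modulo $2$,
this means $w_{j+1}+w_{j-1}=2\alpha_jw_j$. If the $\alpha_j$ are positive, it is
equivalent to
\begin{equation}\label{rec}
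\zeta_{j+1}+\zeta_{j-1}=2\sqrt{\alpha_0\alpha_1}\,\zeta_j,
\qquad\zeta_j=\sqrt{\alpha_j}\,w_j .
\end{equation}

Let $w$ be the Jacobi field with $w(d/2)=0$ and $w'(d/2)=1$. On bounded time
intervals, the trajectory leaving $(d/2,0)$ at a small angle $\epsilon>0$ has height
$\epsilon w+O(\epsilon^2)$. If $w$ took a negative value after $d/2$, this trajectory
would return to the chord. Until its first return it stays in $\overline D$, so it is
a path with endpoints in $K$. It would then lie in $K$, which is impossible because
$(d/2,0)$ is exposed.

A nonzero Jacobi field changes sign at each zero, so $w>0$ on $]d/2,+\infty[$. The
recurrence now gives $\alpha_0,\alpha_1>0$. If $\alpha_0\alpha_1<1$, every nonzero
solution of \eqref{rec} changes sign infinitely often. This proves \eqref{e3}, and
hence ii).

\subsection*{Step 4: a beam on the free side}

Let an admissible chord be given. We straighten $D$ by the coordinate
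\[
s=d\,\frac{x+a(y)}{d+a(y)+b(y)}=x-\tfrac12m(x)y^2+O(y^3),\qquad
m(x)=-a''(0)+\frac xd\big(a''(0)+b''(0)\big).
\]
The lateral sides are $s=0$ and $s=d$, and $dx\,dy=(1+O(y^2))\,ds\,dy$. The $j$-th leg
$[jd,(j+1)d]$ of the unfolded orbit is parametrized by
\[
\sigma_j(s)=jd+s\quad(j\text{ even}),\qquad
\sigma_j(s)=(j+1)d-s\quad(j\text{ odd}).
\]

Let $w$ be the Jacobi field on $[0,+\infty[$ with $\zeta_j=e^{j\mu d}$ if $\mu>0$, and
$\zeta_j=1+j$ if $\mu=0$. For some $c_1>0$,
\begin{equation}\label{w}
1\lesssim w(\sigma)\lesssim(1+\sigma)e^{\mu\sigma},\qquad
w(\sigma+2d)\geq\Big(1+\frac{c_1}{1+\sigma}\Big)w(\sigma).
\end{equation}
The function $q=w'/w$ is bounded and satisfies $q'+q^2=0$ on each leg. So all its
derivatives are bounded on each leg, uniformly in $j$. Define $p$ by
\[
p(\sigma_j(s))=q(\sigma_j(s))+(-1)^jm(s).
\]
The jumps $2a''(0)$ and $2b''(0)$ of $q$ are cancelled by those of the second term, so
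$p$ is continuous.

For $\delta>0$, $0<\varepsilon\leq1$, and a fixed $\varphi\in C_0^\infty(]0,1[)$ with
$\Vert\varphi\Vert_{L^2}=1$, we set
\[
\Phi(\sigma,y)=\sigma+\tfrac12p(\sigma)y^2,\qquad
A(\sigma,y)=\frac1{\sqrt{\varepsilon\delta w(\sigma)}}\,
\varphi\Big(\frac1\varepsilon\Big(\frac y{\delta w(\sigma)}-1\Big)\Big).
\]
Both functions are continuous in $\sigma$ and smooth on each closed leg. Let $A^*$ be
$(\varepsilon\delta w)^{-1/2}$ times the indicator function of
$\{\delta w\leq y\leq(1+\varepsilon)\delta w\}$. Then
\begin{equation}\label{amp}
2A_\sigma+2qyA_y+qA=0,\qquad
|\partial_\sigma^{l}(y\partial_y)^{l'}A|\lesssim\varepsilon^{-l-l'}A^*
\quad(l+l'\leq2),
\end{equation}
and $A$ and $A^*$ have norm $1$ in $L^2(dy)$ for each $\sigma$. Given a function
$\psi(\sigma)$ which is bounded together with its first two derivatives, and
$\tau\in\mathbb C$, we define on $D$
\[
u_j=\big(e^{ik\Phi+i\tau\sigma}\psi A\big)\big|_{\sigma=\sigma_j(s)} .
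\]

\begin{lemma}\label{l4}
Let $\lambda=k+\tau$, with $k$ large and $|\tau|\leq2\ln k$. Where
$k^{-1/2}\leq y\leq y_0$ we have, uniformly in $j$,
\[
(-\Delta-\lambda^2)u_j=e^{ik\Phi+i\tau\sigma}
\Big(-2ik\psi'A+O\big(\varepsilon^{-2}(k^2y^3+y^{-2})A^*\big)\Big)
\Big|_{\sigma=\sigma_j(s)} .
\]
\end{lemma}

\begin{proof}
We compute in the Euclidean coordinates $(x,y)$, with $\sigma=\sigma_j(s)$. The choice
of $p$ gives
\[
\Phi=\sigma_j(x)+\tfrac12q(\sigma_j(x))y^2+y^3r_j(x,y),
\]
where $q$ is continued smoothly from the $j$-th leg and $r_j$ is bounded in $C^2$.
Since $q'+q^2=0$,
\[
|\nabla\Phi|^2=1+O(y^3),\qquad\partial_y\Phi=qy+O(y^2),\qquad\Delta\Phi=q+O(y).
\]
Moreover $\nabla\Phi\cdot\nabla\sigma$ and $|\nabla\sigma|^2$ are $1+O(y^2)$, while
$\partial_y\sigma=O(y)$ and $\Delta\sigma=O(1)$. With $\Theta=k\Phi+\tau\sigma$ and
$F=\psi A$,
\[
e^{-i\Theta}(\Delta+\lambda^2)(e^{i\Theta}F)
=(\lambda^2-\nabla\Theta\cdot\nabla\Theta)F
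+i(2\nabla\Theta\cdot\nabla F+F\Delta\Theta)+\Delta F .
\]
By \eqref{amp}, the first term is $O((k^2y^3+k|\tau|y^2)A^*)$ and the third is
$O(\varepsilon^{-2}y^{-2}A^*)$. The second equals
\[
ik(2F_\sigma+2qyF_y+qF)+O\big(\varepsilon^{-1}(ky+|\tau|)A^*\big),
\]
and its main part is $2ik\psi'A$. Finally $k|\tau|y^2$, $ky$ and $|\tau|$ are all
$O(k^2y^3)$ in the stated range.
\end{proof}

Now fix $M>0$ and $\beta>0$ with $\mu M<\frac16-2\beta$, and take
\begin{equation}\label{par}
T=M\ln k,\qquad\delta=k^{-1/2+\beta},\qquad\varepsilon=(\ln k)^{-2}.
\end{equation}
By \eqref{w}, for $k$ large and $0\leq\sigma\leq T$, the support of $A^*$ lies in
\begin{equation}\label{supp}
k^{-1/2+\beta}\lesssim y\leq k^{-1/3-\beta}.
\end{equation}
For a function $\phi$ supported in $]0,T[$, put
\[
U[\phi]=\sum_{j\geq0}(-1)^j\big(e^{ik\Phi}\phi A\big)\big|_{\sigma=\sigma_j(s)},
\]
and extend it by zero from $D$ to $\Omega$. The sum has $O(\ln k)$ nonzero terms.

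If $\phi$ is smooth, $U[\phi]$ is smooth on $\overline D$ and vanishes near $y=0$ and
$y=y_0$. It also vanishes on the lateral sides. Indeed $\sigma_{2n}(d)=\sigma_{2n+1}(d)$
and $\sigma_{2n-1}(0)=\sigma_{2n}(0)$, so the terms cancel in pairs by continuity of
$\Phi$ and $A$, and the remaining term vanishes since $\phi(0)=0$. Hence
$U[\phi]\in H^2\cap H^1_0(\Omega)$, and $\chi=1$ on its support when $k$ is large. The
points where $\Ob$ touches the chord from below play no role.

Summing Lemma \ref{l4} over $j$ and using \eqref{supp}, we obtain, for $\psi$
supported in $]0,T[$, $\im\tau\geq0$ and $|\tau|\leq2\ln k$,
\begin{equation}\label{quasi}
(-\Delta-\lambda^2)U[e^{i\tau\sigma}\psi]
=-2ik\,U[e^{i\tau\sigma}\psi']+O_{L^2}(k^{1-\beta}).
\end{equation}

We also need the norm of $U[\phi]$. If $\phi$ and $\phi'$ are bounded uniformly in
$k$, then
\begin{equation}\label{norm}
\Vert U[\phi]\Vert^2=\int_0^T|\phi(\sigma)|^2\,d\sigma+O(k^{-1/2}).
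\end{equation}
To see this, expand the square. The diagonal terms add up to
$\int|\phi|^2+O(k^{-2/3}\ln k)$. Two different terms whose indices have the same parity
have disjoint supports, because \eqref{w} gives
$w(\sigma+2d)>(1+\varepsilon)w(\sigma)$ for $\sigma\leq T$. If $j$ and $j'$ have
opposite parities, the integrand is $e^{\pm2iks}$ times a function which is
$O(A^*(\sigma_j)A^*(\sigma_{j'}))$, and whose $s$-derivative is
$O\big((ky^2+\varepsilon^{-1})A^*(\sigma_j)A^*(\sigma_{j'})\big)$. One integration by
parts in $s$ and the Cauchy--Schwarz inequality in $y$ bound the integral by
$O(k^{-2/3})$. There are $O((\ln k)^2)$ such pairs, and \eqref{norm} follows.

\subsection*{Step 5: the lower bounds}

Let $u\in H^2\cap H^1_0(\Omega)$ be such that $\chi=1$ on its support. Then
\begin{equation}\label{inv}
u=\chi R(\lambda)\chi\,(-\Delta-\lambda^2)u
\end{equation}
for $\im\lambda>0$, and by continuity for real $\lambda>0$. We apply this with
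$\lambda=k$ and $u=U[\psi]$, where $\psi(\sigma)=\psi_0(\sigma/T)$ and
$0\neq\psi_0\in C_0^\infty(]0,1[)$. By \eqref{quasi} and \eqref{norm},
\[
\Vert u\Vert=(1+o(1))\,T^{1/2}\Vert\psi_0\Vert,\qquad
\Vert(-\Delta-k^2)u\Vert=(1+o(1))\,2kT^{-1/2}\Vert\psi_0'\Vert .
\]
Consequently
\[
\Vert\chi R(k)\chi\Vert\geq(1+o(1))\,\frac{M\ln k}{2k}\,
\frac{\Vert\psi_0\Vert}{\Vert\psi_0'\Vert}.
\]
This proves iii), and completes the proof of Theorem \ref{t2}. The supremum of
$\Vert\psi_0\Vert/\Vert\psi_0'\Vert$ is $1/\pi$, and $M$ is any number with $6\mu M<1$.
This gives \eqref{e5}.

To prove \eqref{e6}, assume that $\mu=0$ and use instead the $2d$-periodic Jacobi field
given by $\zeta_j=1$. Take $\psi=1$, $\tau=0$, $\varepsilon=1$, $\delta=k^{-2/5}$ and
$u=u_0-u_1$. This function vanishes at $s=d$. It also vanishes at $s=0$ when
$e^{2ikd}=1$, because $p$ and $A$ are continuous and periodic. As in \eqref{norm},
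$\Vert u\Vert^2=2d+o(1)$. Lemma \ref{l4} gives
\[
\Vert(-\Delta-k^2)u\Vert\lesssim k^2\delta^3+\delta^{-2}=2k^{4/5},
\]
and \eqref{e6} follows from \eqref{inv}.

\section{Proof of Theorem \ref{t3}}

Choose $M>c$ and $\beta>0$ with $\mu M<\frac16-2\beta$, and keep the parameters
\eqref{par}. Put $t=c\ln k$, and fix $\eta\in\,]0,1]$ with $\eta c\leq\beta/2$. Let
$\psi\in C_0^\infty(]0,T[)$ be equal to $1$ on $[1,T-1]$, and bounded together with its
first two derivatives uniformly in $k$. We define two entire functions of $\tau$ with
values in $L^2(\Omega)$,
\[
u(\tau)=U[e^{i\tau\sigma}\psi],\qquad
f(\tau)=-2ik\,U[e^{i\tau\sigma}\psi'\mathbf 1_{[0,1]}].
\]
We have $\Vert f(\tau)\Vert\lesssim k$ for $\im\tau\geq-H$. On the segment
$\Gamma=[-\ln k,\ln k]+i\eta$, equations \eqref{quasi} and \eqref{inv} give
\[
u(\tau)=\chi R(k+\tau)\chi\,\big(f(\tau)+g(\tau)\big),\qquad
\Vert g(\tau)\Vert\lesssim k\big(e^{-\eta T}+k^{-\beta}\big).
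\]
On $\Gamma$ we also have $\Vert R(k+\tau)\Vert\lesssim k^{-1}$, by the spectral
theorem.

We multiply this identity by $e^{-\tau^2-i\tau t}$ and integrate over $\Gamma$. The
contribution of $g$ is
\[
O\big(e^{-\eta(T-t)}+k^{\eta c-\beta}\big)=o(1).
\]
On the left side, the Gaussian integral gives
\[
\int_\Gamma e^{-\tau^2-i\tau t}u(\tau)\,d\tau
=\sqrt\pi\,U\big[e^{-(\sigma-t)^2/4}\psi\big]+O(k^{-\infty}).
\]
By \eqref{norm}, the square of the norm of this function tends to $\pi\sqrt{2\pi}$.
Thus, for $k$ large,
\begin{equation}\label{low}
\Big\Vert\int_\Gamma e^{-\tau^2-i\tau t}\,\chi R(k+\tau)\chi\,f(\tau)\,d\tau
\Big\Vert\geq1 .
\end{equation}

Assume that $Q_k$ contains no resonance, and let $S$ be the supremum in \eqref{e7}. We
can replace $\Gamma$ in \eqref{low} by the other three sides of the rectangle
$[-\ln k,\ln k]+i[-H,\eta]$. The vertical sides contribute $O(k^{-\infty})S$, because
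of the Gaussian factor. The bottom side contributes $O(e^{-Ht}kS)$. Hence
$1\lesssim k^{1-cH}S$, which is \eqref{e7}.

\end{document}
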